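\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cE}{\mathcal E}

\title{The Exact Range of Validity of the Bootstrap\\ in High-dimensional Linear Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the sampling distribution of a least squares estimator can be estimated, by any method, in a linear model with a fixed design, $s$ fitted coefficients and i.i.d.\ errors of unknown law. The residual bootstrap requires $s/n\to0$. First, we show that for every design the $m$-th cumulant of the errors can be estimated at the rate $(1+N_m)^{-1/2}$ and no faster, where $N_m$ is the sum of the $m$-th powers of the entries of the residual projection matrix. Second, for errors with exponential tails we construct a tuning-free bootstrap that is consistent for all contrasts whenever any method is, namely when $N_m\to\infty$ for each $m$. This holds for all designs if and only if $n-2s\to\infty$. For symmetric errors the corresponding condition is $n-s=n^{1-o(1)}$, and without a tail assumption every method needs $s/n\to0$. Third, for smooth errors and studentized contrasts with spread-out weights, we obtain the accuracy $n^{-1+\delta}$ for all designs with $s/n$ bounded below $1/2$, which is optimal up to the factor $n^\delta$. The results apply with $p\gg n$ candidate predictors after the Lasso or any other consistent selection method.
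\end{abstract}

\section{Introduction}

Suppose that a response vector $Y\in\mathbb R^n$ is generated by
\begin{equation}\label{model}
Y=X\beta^*+\epsilon ,
\end{equation}
where the $n\times p$ matrix $X$ is not random and $\epsilon_1,\dots,\epsilon_n$ are i.i.d.\ from an unknown law $F$ with mean zero. The support $S$ of $\beta^*$ has size $s<n$, while $p$ may be much larger than $n$.

Liu and Yu \cite{LY} proposed to select a model with the Lasso, refit it by modified least squares (Lasso+mLS), and bootstrap the residuals. For Gaussian errors they proved that this estimates the joint law of the refitted coefficients when $s^2/n\to0$, even for exponentially large $p$. Once selection is correct, $p$ plays no further role. What limits the bootstrap is $s$.

The known limits are due to Bickel and Freedman \cite{BF83}. For a single contrast, such as a coefficient or a fitted value, the residual bootstrap is valid for all designs if $s/n\to0$. It can fail if $s/n\to c>0$, even after the residuals are rescaled. In that regime the normal approximation also fails for some contrast \cite{Huber}. El Karoui and Purdom \cite{EP} showed that the residual and paired bootstraps can be badly miscalibrated there for robust regression, even with Gaussian designs.

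These negative results concern particular algorithms. They do not say whether the information needed for inference has been lost, or has only been used badly. How many coefficients can be fitted before \emph{no} bootstrap works? We answer this question exactly.

\textbf{Our contributions} are the following. Let $M$ be the projection that maps $Y$ to its residuals, and put $N_m=\sum_{i,j}M_{ij}^m$.
\begin{enumerate}
\item For every design, $N_m$ is the effective sample size for the $m$-th cumulant of $F$: the minimax rate is $(1+N_m)^{-1/2}$ (Theorem~\ref{th:cum}).

\item For errors with exponential tails, we give a necessary and sufficient condition for the law of a given contrast to be estimable under a given sequence of designs (Theorem~\ref{th:contrast}). We construct a \emph{cumulant bootstrap} that is valid for all contrasts whenever any procedure is (Theorem~\ref{th:boot}).

\item We find the largest dimension at which inference is possible for all designs and all contrasts (Theorem~\ref{th:thresh}):
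\begin{center}
\begin{tabular}{ll}
\hline
Errors & Necessary and sufficient condition\\ \hline
finite variance & $s/n\to0$\\
exponential tails & $n-2s\to\infty$\\
symmetric, with exponential tails & $n-s=n^{1-o(1)}$\\ \hline
\end{tabular}
\end{center}

\item Second-order accuracy is also attainable when $s$ is proportional to $n$, and we prove a nearly matching lower bound (Theorem~\ref{th:second}).

\item The results transfer to Lasso+mLS with $p\gg n$. For smooth, strongly convex M-estimators with a fixed design, they give a valid bootstrap for all but a vanishing fraction of the coefficients (Corollaries~\ref{co:lasso}--\ref{co:M}).
\end{enumerate}

For a given model we make no assumption on leverages, eigenvalues or the way the design was generated. The essential assumption is that the errors are i.i.d. When the model is selected from the data we assume, as in \cite{LY}, that selection is consistent. This needs a lower bound on the nonzero coefficients, without which refitted intervals can mislead \cite{LP}. Inference without such a bound is a different problem \cite{CG}, and we do not treat it.

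Estimating skewness and kurtosis from residuals is an old subject. The sums $N_3$ and $N_4$ appear as normalizing constants in Anscombe \cite{Ans}, and unbiased estimators are developed in \cite{Puk,MP}. Identification of a law from linear forms in independent variables is studied in \cite{Kot,SR}. To our knowledge, the matching bounds for all orders and all designs, and the resulting thresholds, are new.

The closest bootstrap proposal is in \cite{EP}. It removes an approximately Gaussian component from the residuals by deconvolution, and so relies on the design being of Gaussian type. Lopes \cite{Lopes} allows proportional dimension for designs that are nearly of low rank. Other work with many covariates proves asymptotic normality of suitably regular contrasts \cite{CJN,LBE} or constructs permutation tests \cite{LB,WWW}, without estimating a non-normal sampling law. Earlier higher-order results for the regression bootstrap, with or without selection, require $s=o(n)$ \cite{Nav,Mam89,CL}.

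\textbf{Notation.} We write $\|\cdot\|$ for the Euclidean norm of a vector or tensor, and $\kappa_m$ for the $m$-th cumulant of $F$. For a unit vector $a$ of any length, $G_a(F)$ is the law of $\sum_ia_i\epsilon_i$ and $\pi_m(a)=\sum_ia_i^m$. The $m$-th cumulant of $G_a(F)$ is then $\kappa_m\pi_m(a)$. The Mallows distance $d(F,G)$ is the infimum of $(E\|U-V\|^2)^{1/2}$ over $U\sim F$ and $V\sim G$. Convergence in $d$ is equivalent to weak convergence together with convergence of second moments \cite{BF81}. The design and the contrast depend on $n$, and $F$ does not.

Section 2 contains the general results. Sections 3 and 4 apply them to Lasso+mLS and to M-estimators. Section 5 gives examples and Section 6 concludes. The longer proofs are in the Appendix.

\section{Asymptotic Properties of the Cumulant Bootstrap in a Given Model}

In this section $S$ is known and $X_S$ has rank $s$, with $1\le s<n$.

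\subsection{Definitions and Assumptions}

Let $H$ be the orthogonal projection onto the column space of $X_S$ and let $M=I-H$. The least squares estimator is $\tilde\beta_S$, and the residual vector is $\hat\epsilon=MY=M\epsilon$. For any nonzero $c\in\mathbb R^s$,
\[
\frac{c^T(\tilde\beta_S-\beta_S^*)}{\{c^T(X_S^TX_S)^{-1}c\}^{1/2}}=a^T\epsilon
\]
for a known unit vector $a$ with $Ha=a$. We call such a vector a \emph{contrast}.

\begin{definition}\label{def:est}
Given sequences of designs and unit vectors $a$, the law $G_a$ is \emph{estimable over} a class $\mathcal F$ if there are statistics $\hat G_n(Y)$, possibly randomized, such that for every $F\in\mathcal F$ and $\eta>0$,
\[
\sup_{\beta_S^*}P\{d(\hat G_n,G_a(F))>\eta\}\to0 .
\]
\end{definition}

Every bootstrap distribution is such a statistic, as is every normal or other analytic approximation. We use two assumptions on $F$.

\medskip
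\emph{Assumption (a): $F$ has mean zero and variance $\sigma^2\in(0,\infty)$.}

\emph{Assumption (b): $E\exp(t|\epsilon_1|)<\infty$ for some $t>0$.}
\medskip

Let $\cE$ be the class of laws satisfying (a) and (b), and let $\cE_{sym}$ consist of its symmetric members.

Write $M_j$ for the $j$-th column of $M$, so that $\langle M_i,M_j\rangle=M_{ij}$. For $m\ge2$ define
\begin{equation}\label{Nm}
w_{jm}=\sum_iM_{ij}^m,\qquad
N_m=\sum_jw_{jm}=\Big\|\sum_jM_j^{\otimes m}\Big\|^2 .
\end{equation}
Thus $0\le N_m\le N_2=n-s$. The $m$-th cumulant of $\hat\epsilon_j$ is $\kappa_mw_{jm}$. Each cumulant is multiplied by a different factor, which is why rescaling the residuals does not recover $F$.

To undo these factors we use Appell polynomials \cite{AT}. For a sequence $c=(c_2,c_3,\dots)$ they are defined by the formal series
\begin{equation}\label{appell}
\sum_{m\ge0}A_m(x;c)\frac{t^m}{m!}=\exp\Big(tx-\sum_{l\ge2}c_l\frac{t^l}{l!}\Big).
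\end{equation}
Define $\hat\kappa_2,\hat\kappa_3,\dots$ recursively. If $N_m<1$, put $\hat\kappa_m=0$. Otherwise let $\hat\kappa_m$ solve
\begin{equation}\label{esteq}
\sum_{j=1}^nA_m\big(\hat\epsilon_j;(\hat\kappa_lw_{jl})_{l\ge2}\big)=0 .
\end{equation}
The left side involves only $\hat\kappa_2,\dots,\hat\kappa_m$, and it is affine in $\hat\kappa_m$ with slope $-N_m$. For example,
\[
\hat\kappa_2=\frac{\|\hat\epsilon\|^2}{n-s},\qquad
\hat\kappa_3=\frac1{N_3}\sum_j\big(\hat\epsilon_j^3-3\hat\kappa_2M_{jj}\hat\epsilon_j\big)\quad(N_3\ge1).
\]

We turn cumulants into a law by approximate moment matching, as in \cite{KV,WY}. Given $a$, convert the cumulants $0,\hat\kappa_2\pi_2(a),\hat\kappa_3\pi_3(a),\dots$ formally into moments $\hat\mu_m$. Call a mean-zero law $G$ on the grid $\{j/n:|j|\le n^2\}$ \emph{$k$-admissible} if
\begin{equation}\label{LP}
\Big|\int x^m\,dG(x)-\hat\mu_m\Big|\le1/k\qquad(2\le m\le k).
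\end{equation}
Take the largest $k\le n$ for which such a law exists. Each check is a linear program, and $k=1$ is always feasible. Let $\hat G_a$ be the $k$-admissible law whose probability vector has the smallest norm.

\begin{definition}
Let $\hat F$ be $\hat G_a$ for the one-term vector $a=(1)$. The \emph{cumulant bootstrap} draws $\epsilon_1^*,\dots,\epsilon_n^*$ independently from $\hat F$ and sets $Y^*=X_S\tilde\beta_S+\epsilon^*$.
\end{definition}

When $F$ is known to be symmetric, we instead put $\hat\kappa_m=0$ for every odd $m$. We call this the symmetric version.

\subsection{Estimation of the Error Cumulants}

\begin{theorem}\label{th:cum}
Fix $m\ge2$.

(i) For all $L,\eta>0$ there is $C=C(m,L,\eta)$ such that, for every $n$, every design and every mean-zero $F$ with $E\epsilon_1^{2m}\le L$,
\[
P\big\{|\hat\kappa_m-\kappa_m|>C(1+N_m)^{-1/2}\big\}\le\eta .
\]

(ii) There is a family $\{F_\theta:0\le\theta\le1\}\subset\cE$, depending only on $m$ and having a uniformly bounded exponential moment, such that for every $n$, every design and every estimator $\tilde\kappa(Y)$,
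\[
\sup_{\theta,\beta_S^*}P\big\{|\tilde\kappa-\kappa_m|\ge\tfrac14(1+N_m)^{-1/2}\big\}\ge\tfrac13 .
\]
\end{theorem}

\noindent\textbf{Remark 2.1.} For odd $m$ the terms of $N_m$ can cancel, so that $N_m$ is far smaller than $\sum_{i,j}|M_{ij}|^m$. Part (i) holds because the noise in \eqref{esteq} cancels to the same degree. In part (ii), the laws $F_\theta$ differ in their $m$-th cumulant and in no other.

\subsection{Validity of the Bootstrap}

We first treat one contrast at a time.

\begin{theorem}\label{th:contrast}
For any sequences of designs and unit vectors $a$, the law $G_a$ is estimable over $\cE$ if and only if
\begin{equation}\label{crit}
\frac{\pi_m(a)^2}{1+N_m}\to0\qquad\text{for every }m\ge2 .
\end{equation}
In that case $\hat G_a$ is consistent. The same holds over $\cE_{sym}$, with the symmetric version and with $m$ restricted to even integers.
\end{theorem}

The next theorem says that the cumulant bootstrap handles all contrasts unless some contrast defeats every method.

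\begin{theorem}\label{th:boot}
For any sequence of designs the following are equivalent.
\begin{enumerate}
\item[(i)] $N_m\to\infty$ for every $m\ge2$.
\item[(ii)] $d(\hat F,F)\to_p0$ for every $F\in\cE$.
\item[(iii)] $\sup_ad(G_a(\hat F),G_a(F))\to_p0$ for every $F\in\cE$, where $a$ ranges over unit vectors of any length.
\item[(iv)] For every sequence of contrasts $a$, the law $G_a$ is estimable over $\cE$.
\end{enumerate}
The same holds over $\cE_{sym}$, with the symmetric version and with $m$ restricted to even integers.
\end{theorem}

\noindent\textbf{Remark 2.2.} The error in predicting a new response at a given point is a known linear form in $n+1$ errors. Hence (iii) also covers prediction.

\subsection{The Largest Possible Number of Predictors}

Say that a sequence $s=s_n$ is \emph{feasible} for $\mathcal F$ if $G_a$ is estimable over $\mathcal F$ for every sequence of designs of rank $s$ and every sequence of contrasts.

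\begin{theorem}\label{th:thresh}
(i) For the class of laws satisfying (a), $s$ is feasible if and only if $s/n\to0$. This condition remains necessary for symmetric laws with all moments finite.

(ii) For $\cE$, $s$ is feasible if and only if $n-2s\to\infty$.

(iii) For $\cE_{sym}$, $s$ is feasible if and only if $\log(n-s)/\log n\to1$.

In (ii) and (iii), the corresponding version of the cumulant bootstrap is valid for every feasible $s$.
\end{theorem}

Sufficiency in (i) is the theorem of Bickel and Freedman \cite{BF83}. Necessity shows that, under their moment assumption, no other procedure can relax their condition. A tail assumption changes the answer, because every orthogonal projection $M$ of rank $n-s$ satisfies
\begin{equation}\label{key}
N_m\ge m2^{-m}(n-2s)\qquad(m\ge2).
\end{equation}
Thus each observation beyond $2s$ supplies a fixed amount of information about each cumulant, whatever the design.

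\subsection{Second-order Accuracy}

If $\|a\|_\infty\to0$, the normal approximation is already consistent, and the purpose of a bootstrap is greater accuracy. Consider the studentized contrast $T=a^T\epsilon/\hat\kappa_2^{1/2}$.

\medskip
\emph{Assumption (c): $F$ has a positive $C^\infty$ density $f$, and $\int(f^{(j)})^2/f<\infty$ for every $j\ge1$.}

\emph{Assumption (d): $\limsup s/n<1$, and $a$ is a contrast with $\|a\|_\infty=O(n^{-1/2})$.}
\medskip

Here it is enough to match the skewness, for which we use a two-point law as in \cite{RLiu,Mam93}. Put $\hat\gamma=\hat\kappa_3/\hat\kappa_2^{3/2}$. Let $B$ have mean zero and be supported on the two roots of $x^2=2^{3/2}\hat\gamma x+1$. Draw the bootstrap errors as $(Z+B)/\sqrt2$, with $Z$ an independent standard normal variable. They have mean $0$, variance $1$ and third moment $\hat\gamma$. Let $T^*$ be $T$ computed from these errors, and let $P^*$ denote probability given the data.

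\begin{theorem}\label{th:second}
(i) Under (a)--(d), for every $\delta>0$,
\[
\sup_x|P^*(T^*\le x)-P(T\le x)|=O_p\Big(\frac{n^\delta}{\sqrt{n(1+N_3)}}\Big).
\]
In particular, the error is $O_p(n^{-1+\delta})$ for every sequence of designs with $\limsup s/n<1/2$.

(ii) Assume (d), and take the family $F_\theta$ of Theorem~\ref{th:cum} with $m=3$. It satisfies (a)--(c) uniformly in $\theta$. There is $c>0$ such that, for large $n$ and every estimator $\hat P(Y)$,
\[
\sup_{\theta,\beta_S^*}P\Big\{|\hat P-P(T\le0)|\ge\frac{c\,|\pi_3(a)|}{\sqrt{1+N_3}}\Big\}\ge\frac13 .
\]
\end{theorem}

\noindent\textbf{Remark 2.3.} The two bounds agree up to $n^\delta$ whenever $|\pi_3(a)|$ is of order $n^{-1/2}$, for example when the weights $a_i$ are equal.

\section{Asymptotic Properties of the Cumulant Bootstrap after Lasso+mLS}

Now $S$ is unknown. Let $\hat S$ be the support of a minimizer of $\|Y-X\beta\|^2+\lambda_n\|\beta\|_1$. Lasso+mLS \cite{LY} applies least squares to $X_{\hat S}$ after discarding the singular values of $X_{\hat S}/\sqrt n$ that lie below a threshold $\tau_n\to0$. Write $C_{11}=X_S^TX_S/n$ and $C_{21}=X_{S^c}^TX_S/n$.

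\medskip
\emph{Assumption (e): every column of $X$ has norm $\sqrt n$, and the eigenvalues of $C_{11}$ are at least a constant $\Lambda_{min}>0$.}

\emph{Assumption (f) (Irrepresentable condition \cite{ZY}): $\|C_{21}C_{11}^{-1}\mathrm{sign}(\beta_S^*)\|_\infty\le1-\eta_0$ for a constant $\eta_0>0$.}

\emph{Assumption (g): $\lambda_n/(\sqrt n\log(np))\to\infty$ and $\min_{j\in S}|\beta_j^*|\ge\lambda_n\sqrt s/(n\Lambda_{min})$.}

\begin{corollary}\label{co:lasso}
Assume (a), (b) and (e)--(g), and compute $\hat F$ from the model $\hat S$. If $n-2s\to\infty$, or more generally if $X_S$ satisfies Theorem~\ref{th:boot}(i), then
\[
\sup_ad(G_a(\hat F),G_a(F))\to_p0 .
\]
Moreover, Lasso+mLS equals the least squares estimator on $S$ with probability tending to one.
\end{corollary}

\begin{proof}
Lemma~\ref{le:lasso} in Appendix~\ref{A} gives $P(\hat S=S)\to1$. On this event, for large $n$, no singular value is discarded and all statistics agree with those of Section 2. Apply \eqref{key} and Theorem~\ref{th:boot}.
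\end{proof}

The bootstrap samples are fitted in the model $\hat S$, so selection is not repeated. The resulting intervals have the nominal coverage in the limit.

\begin{corollary}\label{co:cover}
In addition, suppose that $F$ has no atoms. For any sequence of unit vectors $a$ and any $\alpha\in(0,1)$, the $\alpha$-quantile $\hat q_\alpha$ of $G_a(\hat F)$ satisfies $P(a^T\epsilon\le\hat q_\alpha)\to\alpha$.
\end{corollary}

\noindent\textbf{Remark 3.1.} The Lasso enters only through $P(\hat S=S)\to1$. Any consistent selection method, followed by least squares, can replace it.

\smallskip
\noindent\textbf{Remark 3.2.} Let $G_n$ be the joint law of $\sqrt n(\tilde\beta_S-\beta_S^*)$ in the model $S$, and let $G_n^*$ be its bootstrap version. Coupling the errors coordinate by coordinate gives $d^2(G_n,G_n^*)\le s\,d^2(\hat F,F)/\Lambda_{min}=o_p(s)$. In \cite{LY} the conclusion is $o_p(1)$, under $s^2/n\to0$. That conclusion cannot hold uniformly for any method when $s$ is proportional to $n$. Indeed, for Gaussian errors and $C_{11}=I$, changing $\sigma$ by $n^{-1/2}$ cannot be detected reliably, yet it moves $G_n$ by $\sqrt{s/n}$.

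\section{Asymptotic Properties of the Cumulant Bootstrap for M-estimators}

Since $\hat F$ estimates $F$ itself, it also serves for nonlinear estimators. Let $\rho$ be a $C^2$ loss with $0<c_1\le\rho''\le c_2$, and let $\hat\beta^\rho$ minimize $\sum_i\rho(y_i-x_{i,S}^T\beta)$. Let $J_j$ be the law of $\sqrt n(\hat\beta^\rho_j-\beta_j^*)$. Let $J_j^*$ be the same law with $\hat F$ in place of $F$.

\begin{corollary}\label{co:M}
Assume (a), (b), (e), $\liminf s/n>0$, and that $N_m\to\infty$ for every $m\ge2$. Then
\[
\frac1s\sum_{j\in S}d^2(J_j^*,J_j)\to_p0 .
\]
For symmetric errors, the symmetric version gives this conclusion whenever $0<\liminf s/n\le\limsup s/n<1$.
\end{corollary}

\begin{proof}
The estimation error depends only on $\epsilon$. Let $v$ be the difference of the errors produced by $\epsilon$ and $\epsilon^*$. Subtracting the two estimating equations gives $X_S^TD(\epsilon-\epsilon^*-X_Sv)=0$, where $D$ is diagonal with entries in $[c_1,c_2]$. Multiplying by $v^T$ yields $\|X_Sv\|\le(c_2/c_1)\|\epsilon-\epsilon^*\|$. Couple the errors optimally, coordinate by coordinate. Then
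\[
\sum_jd^2(J_j^*,J_j)\le(c_2/c_1)^2\Lambda_{min}^{-1}\,n\,d^2(\hat F,F),
\]
and Theorems~\ref{th:boot} and \ref{th:thresh} finish the proof.
\end{proof}

This is the regime in which \cite{EP} found the usual bootstraps to fail. The corollary requires neither a random design nor asymptotic normality.

\section{Examples}

\subsection{Group Effects}

Fit a separate mean to each of $s=n/g$ groups of size $g$. Then
\[
N_m=n\{(1-1/g)^m+(g-1)(-1/g)^m\}.
\]
For $g\ge3$ every $N_m$ is of order $n$, so the cumulant bootstrap gives valid intervals for the individual group means. For $g=2$ all odd $N_m$ vanish: differences within pairs cannot distinguish $F$ from its mirror image. Inequality \eqref{key} shows that no design produces an obstruction earlier than this familiar one.

\subsection{Gaussian Designs}

Let $X_S$ have i.i.d.\ standard normal entries, with $s/n\to c\in(0,1)$, and condition on it. For a fixed unit vector $v$, the variable $v^TMv$ has a beta law and concentrates exponentially around $1-s/n$. Polarization and a union bound give $\max_{i,j}|M_{ij}-(1-c)1\{i=j\}|\to0$ almost surely. Hence $N_m/n\to(1-c)^m$ for $m\ge3$.

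The cumulant bootstrap is therefore valid for every $c<1$, and Theorem~\ref{th:second} gives the accuracy $n^{-1+\delta}$. By contrast, each residual has asymptotic skewness $(1-c)^{3/2}$ times that of the errors, and rescaling does not change this factor.

\section{Conclusion}

With i.i.d.\ errors having exponential tails, the numbers $N_m$ decide whether the law of a least squares contrast can be estimated. The condition $s/n\to0$ of the residual bootstrap can then be replaced by $n-2s\to\infty$, and no weaker condition on $s$ suffices for all designs. The same conclusions hold after consistent selection from any number of candidates.

Several questions remain. We give no rate for $d(\hat F,F)$. Estimating $F$ is a deconvolution problem, so convergence may be slow for contrasts dominated by a few observations. We have not studied finite-sample performance. Finally, we do not know whether Corollary~\ref{co:M} holds for every coefficient.

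\appendix

\section{Model Selection Consistency of the Lasso}\label{A}

We begin with an elementary fact that is used in both appendices.

\begin{lemma}\label{le:comp}
If $F\in\cE$, then $\sup_aE\exp(t_0|a^T\epsilon|)<\infty$ for some $t_0>0$, where $a$ ranges over all unit vectors. Consequently, every sequence $G_a(F)$ has a subsequence that converges in $d$, together with all its moments, to a law determined by its moments.
\end{lemma}

\begin{proof}
Since $F$ has mean zero, $Ee^{t\epsilon_1}\le e^{Ct^2}$ for $|t|\le t_0$. Hence $Ee^{\pm t_0a^T\epsilon}\le e^{Ct_0^2}$. This gives tightness, uniform integrability of all powers, and an exponential moment for every limit.
\end{proof}

\begin{lemma}\label{le:lasso}
Under (a), (b) and (e)--(g), $P(\hat S=S)\to1$.
\end{lemma}

\begin{proof}
This is the argument of \cite{ZY}. Let $z=\mathrm{sign}(\beta^*_S)$, and define $b_{S^c}=0$ and
\[
b_S=\beta_S^*+(X_S^TX_S)^{-1}(X_S^T\epsilon-\lambda_nz/2).
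\]
By Lemma~\ref{le:comp}, the maximum of $p$ forms $|a^T\epsilon|$ with unit weights is $O_p(\log(np))=o_p(\lambda_n/\sqrt n)$. Therefore
\[
\|b_S-\beta_S^*\|_\infty\le o_p(\lambda_n/n)+\frac{\lambda_n\sqrt s}{2n\Lambda_{min}},\qquad
\|X_{S^c}^T(Y-Xb)\|_\infty\le o_p(\lambda_n)+(1-\eta_0)\frac{\lambda_n}2 .
\]
Also $X_S^T(Y-Xb)=\lambda_nz/2$. With probability tending to one, $b_S$ has signs $z$ and $b$ satisfies the optimality conditions, strictly outside $S$. Since $X_S$ has full rank, $b$ is then the unique minimizer.
\end{proof}

\section{Technical details}

\begin{lemma}\label{le:var}
Let $v_0=1$, and let $v_1,\dots,v_k$ satisfy $Ev_j(\epsilon_1)=0$ and $Ev_j(\epsilon_1)^2\le L$, where $L\ge1$. Define a random tensor by $W(i_1,\dots,i_k)=\prod_iv_{\alpha_i}(\epsilon_i)$, where $\alpha_i$ counts the occurrences of $i$ among $i_1,\dots,i_k$. Then $E\langle B,W\rangle^2\le(kL)^k\|B\|^2$ for every nonrandom tensor $B$.
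\end{lemma}

\begin{proof}
The product of two entries of $W$ has expectation zero unless their index tuples have the same set of values. In that case the expectation is at most $L^k$ in absolute value. At most $k^k$ tuples share a set of values. So the second moment matrix of $W$ has absolute row sums, and hence operator norm, at most $(kL)^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cum}(i)]
Put $\Delta_l=\hat\kappa_l-\kappa_l$. We show by induction on $m$ that $(1+N_m)^{1/2}\Delta_m=O_p(1)$, uniformly over the designs and laws in the statement. If $N_m<1$, then $\Delta_m=-\kappa_m$ is bounded. So suppose that $N_m\ge1$. All series below are taken modulo $t^{m+1}$.

Let $W_k$ be the tensor of Lemma~\ref{le:var} with $v_j(x)=A_j(x;\kappa)$, and let $W_0=1$. By \eqref{appell} and the definition of cumulants, $Ev_j(\epsilon_1)=0$ for $1\le j\le m$. Multiplying the series \eqref{appell} of the individual errors, with $tM_{ij}$ in place of $t$, gives
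\[
\exp\Big(t\hat\epsilon_j-\sum_l\kappa_lw_{jl}\frac{t^l}{l!}\Big)=\sum_k\frac{t^k}{k!}\langle M_j^{\otimes k},W_k\rangle .
\]
Multiply both sides by $\exp(-\sum_l\Delta_lw_{jl}t^l/l!)$, sum over $j$, and take the coefficient of $t^m/m!$. Equation \eqref{esteq} becomes
\begin{equation}\label{expand}
0=\sum_{q\ge0}\ \sum_{\substack{l_1,\dots,l_q\ge2,\ k\ge0\\ l_1+\dots+l_q+k=m}}
\frac{(-1)^qm!}{q!\,k!\,l_1!\cdots l_q!}\,\Delta_{l_1}\cdots\Delta_{l_q}\,\langle B_{l_1\dots l_q},W_k\rangle ,
\end{equation}
where $B_{l_1\dots l_q}=\sum_jw_{jl_1}\cdots w_{jl_q}M_j^{\otimes k}$.

Let $R_l=\sum_iM_i^{\otimes l}$, so that $\|R_l\|^2=N_l$ and $w_{jl}=\langle R_l,M_j^{\otimes l}\rangle$. For every tensor $V$ of order $k$,
\[
\langle B_{l_1\dots l_q},V\rangle=\langle R_m,R_{l_1}\otimes\dots\otimes R_{l_q}\otimes V\rangle .
\]
Hence $\|B_{l_1\dots l_q}\|\le(N_mN_{l_1}\cdots N_{l_q})^{1/2}$.

The term of \eqref{expand} with $q=1$ and $l_1=m$ is $-\Delta_mN_m$. In every other term all $l_r$ are less than $m$. By Lemma~\ref{le:var} and the induction hypothesis, such a term is
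\[
O_p\big(N_m^{1/2}\big)\prod_{r=1}^qN_{l_r}^{1/2}|\Delta_{l_r}|=O_p\big(N_m^{1/2}\big).
\]
The number of terms depends only on $m$, so $\Delta_m=O_p(N_m^{-1/2})$. The same induction covers the symmetric version with symmetric $F$, for which $\Delta_l=0$ when $l$ is odd.
\end{proof}

The lower bounds rest on the next three lemmas. Characteristic functions whose ratio is the exponential of a polynomial are familiar from the theory of characterization problems \cite{KLR}. We need an explicit family of them.

\begin{lemma}\label{le:family}
For each $m\ge2$ there is $b\ge1$ such that, for $0\le\theta\le1$,
\begin{equation}\label{chf}
\phi_\theta(t)=\frac{\exp(-t^2/2-t^{2m})}{1+b^2t^2}\,\exp\Big(\theta\frac{(\ii t)^m}{m!}\Big)
\end{equation}
is the characteristic function of a law $F_\theta\in\cE$. These laws have a uniformly bounded exponential moment. Each is the convolution of a probability law with $N(0,1)$, and each is symmetric if $m$ is even. The cumulants of $F_\theta$ are those of $F_0$, except that $\kappa_m$ is increased by $\theta$.
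\end{lemma}

\begin{proof}
Let $k_\theta$ be the inverse Fourier transform of $\exp(-t^{2m}+\theta(\ii t)^m/m!)$. It is real and has integral one, but it need not be positive. Its transform is entire and decays rapidly in horizontal strips. Moving the contour to $\mathrm{Im}\,t=\pm2$ gives $|k_\theta(x)|\le C_me^{-2|x|}$.

Let $\ell(x)=e^{-|x|/b}/(2b)$. Since $|\ell(x-y)/\ell(x)-1|\le e^{|y|/b}-1\le e^{|y|}/b$,
\[
\Big|\frac{(\ell*k_\theta)(x)}{\ell(x)}-1\Big|\le\frac{2C_m}b\le\frac12
\]
for large $b$. Thus $\ell*k_\theta$ is a probability density bounded by $3\ell/2$. Let $F_\theta$ be its convolution with $N(0,1)$. The remaining claims can be read from \eqref{chf}.
\end{proof}

\begin{lemma}\label{le:tv}
For every design, the total variation distance between the laws of $M\epsilon$ under $F_\theta$ and $F_0$ is at most $\frac\theta2\sqrt{N_m/m!}$.
\end{lemma}

\begin{proof}
Write $M=UU^T$ with $U^TU=I_{n-s}$, and let $u_1,\dots,u_n$ be the rows of $U$. It suffices to consider $U^T\epsilon$. Its density has the form $p_\theta=\nu_\theta*\varphi$, where $\nu_\theta$ is a probability law and $\varphi$ is the standard normal density on $\mathbb R^{n-s}$. Its characteristic function is $\prod_j\phi_\theta(\langle u_j,t\rangle)$, whose logarithmic derivative in $\theta$ is $\sum_j(\ii\langle u_j,t\rangle)^m/m!$. The Gaussian factor justifies differentiating the inversion formula, which gives
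\[
\partial_\theta p_\theta=\frac{(-1)^m}{m!}\,\nu_\theta*\sum_j\partial_{u_j}^m\varphi .
\]
The Hermite identity $\int(\partial_u^m\varphi)(\partial_v^m\varphi)/\varphi=m!\langle u,v\rangle^m$ and the Cauchy--Schwarz inequality yield
\[
\|\partial_\theta p_\theta\|_{L^1}\le\frac1{m!}\Big(m!\sum_{i,j}M_{ij}^m\Big)^{1/2}=\sqrt{N_m/m!}\,.
\]
Integrate over $\theta$.
\end{proof}

\begin{lemma}\label{le:two}
Suppose that the laws of $M\epsilon$ under $F$ and $F'$, both satisfying (a), are within $1/4$ in total variation. Let $\psi(F)$ and $\psi(F')$ be points at distance $\Delta$ in a metric space. For every estimator of $\psi$ based on $Y$, there are a value of $\beta_S^*$ and one of the two laws under which the error is at least $\Delta/2$ with probability at least $1/3$.
\end{lemma}

\begin{proof}
Take the prior $X_S\beta_S^*=\tau H\zeta$, with $\zeta$ standard normal. Conditioning on $\epsilon$ shows that the law of $Y$ is within $E\|H\epsilon\|/\tau$ of the law of $M\epsilon+\tau H\zeta$ in total variation. For large $\tau$, the two laws of $Y$ are therefore within $1/3$. The two error probabilities of any test between them sum to at least $2/3$. Apply this to the test that picks the point nearer to the estimate.
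\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cum}(ii)]
Take $\theta=\frac12(1+N_m)^{-1/2}$ in Lemma~\ref{le:tv}, and apply Lemma~\ref{le:two} with $\psi=\kappa_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:contrast}]
\emph{Sufficiency.} The estimator $\hat G_a$ depends on the data only through $M\epsilon$, so $\beta^*_S$ plays no role. It is enough to show that every subsequence has a further subsequence along which $\hat G_a$ is consistent. By Lemma~\ref{le:comp}, we may assume that $G_a(F)$ converges with all its moments to a law $G$ that is determined by its moments $\mu_m$.

Theorem~\ref{th:cum}(i) and \eqref{crit} give $(\hat\kappa_m-\kappa_m)\pi_m(a)\to_p0$. Hence $\hat\mu_m\to_p\mu_m$ for each $m$. Realize the errors as one infinite sequence, and pass to a subsequence along which all these limits hold almost surely.

There are mean-zero laws on the grids whose moments converge to the $\mu_m$. To construct them, truncate a variable with law $G$ at $\pm n/2$, center it, and round it randomly to the grid so as to preserve its mean. It follows that, for each fixed $k$, a $k$-admissible law exists for large $n$. The selected $k$ therefore tends to infinity. By \eqref{LP}, all moments of $\hat G_a$ converge to those of $G$. Thus $d(\hat G_a,G)\to0$.

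\emph{Necessity.} Suppose that $\pi_m(a)^2\ge c(1+N_m)$ along a subsequence, for some $m$ and $c>0$. Since $|\pi_m(a)|\le1$, we have $N_m\le1/c$ and $|\pi_m(a)|\ge\sqrt c$. Fix $\theta=\sqrt c/2$. By Lemma~\ref{le:tv}, the laws $F_0$ and $F_\theta$ satisfy the hypothesis of Lemma~\ref{le:two}.

The $m$-th cumulants of $G_a(F_0)$ and $G_a(F_\theta)$ differ by at least $c/2$. So their Mallows distance is bounded away from zero. Otherwise, by Lemma~\ref{le:comp}, they would have a common subsequential limit and hence the same limiting cumulants. Lemma~\ref{le:two} now shows that $G_a$ is not estimable.

For symmetric errors, the odd cumulants are known in the first part, and the laws used in the second part are symmetric when $m$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:boot}]
(i) implies (ii) by Theorem~\ref{th:contrast} with $a=(1)$.

For (ii) $\Rightarrow$ (iii) we use the coupling of \cite{BF81}. Given $\hat F$, take i.i.d.\ optimally coupled pairs $(U_i,V_i)$ with marginals $F$ and $\hat F$. Both marginals have mean zero, so $E\{\sum_ia_i(U_i-V_i)\}^2=d^2(F,\hat F)$.

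Clearly (iii) implies (iv).

Suppose that (i) fails, so that some $N_m$ is bounded along a subsequence. Off the diagonal $H_{ij}=-M_{ij}$, and on it $H_{ii}^m+M_{ii}^m\ge2^{1-m}$. For odd $m$,
\[
\sum_{i,j}H_{ij}^m+N_m=\sum_i(H_{ii}^m+M_{ii}^m)\ge2^{1-m}n .
\]
For even $m$ the first equality becomes ``$\ge$'', and the conclusion is the same. So for large $n$ in the subsequence, some row $i$ has $\sum_jH_{ij}^m\ge2^{-m}$. The contrast $a_j=H_{ij}/\sqrt{H_{ii}}$, which belongs to the $i$-th fitted value, then has $\pi_m(a)\ge2^{-m}$. Thus \eqref{crit} fails, and so does (iv).

The symmetric case is identical.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:thresh}]
\emph{Part (ii).} We first prove \eqref{key}. Since $M^2=M$,
\[
\sum_{j\ne i}|M_{ij}|^m\le\Big(\sum_{j\ne i}M_{ij}^2\Big)^{m/2}=(M_{ii}-M_{ii}^2)^{m/2}\le2^{-m}.
\]
Bernoulli's inequality gives $M_{ii}^m\ge2^{-m}\{1+m(2M_{ii}-1)\}$. Hence $\sum_jM_{ij}^m\ge m2^{-m}(2M_{ii}-1)$. Summing over $i$ and using $\mathrm{tr}\,M=n-s$ gives \eqref{key}. Sufficiency follows from Theorem~\ref{th:boot}.

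For necessity, if $s\le n/2$, let the columns of $X_S$ be the indicators of $s$ disjoint pairs. If $s>n/2$, use the indicators of $n-s$ disjoint pairs and of the $2s-n$ remaining observations. Each pair contributes zero to $N_3$, so $N_3=\max(n-2s,0)$. If $n-2s\not\to\infty$, Theorem~\ref{th:boot}(i) fails, and hence so does (iv).

\emph{Part (iii).} For even $m$, Jensen's inequality gives $N_m\ge\sum_iM_{ii}^m\ge n(1-s/n)^m$. This tends to infinity if $n-s=n^{1-o(1)}$.

Conversely, suppose that $r=n-s\le n^{1-\delta}$ along a subsequence. Let $M$ project onto the span of the indicators of $r$ disjoint blocks of size $b=\lfloor n/r\rfloor$. Then $N_m=rb^{2-m}$, which tends to zero for a large enough even $m$. Apply Theorem~\ref{th:boot}.

\emph{Part (i).} Let $F_n$ be the empirical law of the errors, and let $\tilde F_n$ be that of the centered residuals. Then $Ed^2(\tilde F_n,F_n)\le\sigma^2(s+1)/n$, and $d(F_n,F)\to0$ almost surely. Together with the coupling in the previous proof, this gives sufficiency, as in \cite{BF83}.

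For necessity we use band-limited densities, a standard source of counterexamples in reconstruction from higher correlations \cite{JK}. Suppose that $s/n\ge c>0$ along a subsequence, and fix an odd integer $g>2/c$. Split the observations into groups of size $g$, leaving fewer than $g$ over. For large $n$ there is a design of rank $s$ whose column space contains the indicators of all groups and of all leftover observations. Then $M\epsilon$ is a function of the errors centered within groups.

Let $k$ be a symmetric density whose characteristic function $\hat k$ is smooth and supported in $[-1,1]$. For example, normalize the square of the Fourier transform of a smooth even bump supported in $[-1/2,1/2]$. The functions $k(x)\{1\pm\cos(2gx)\}$ are symmetric densities with all moments finite. Their characteristic functions are
\[
\phi_\pm(t)=\hat k(t)\pm\tfrac12\{\hat k(t-2g)+\hat k(t+2g)\}.
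\]
The law of the centered errors in a group is determined by $\prod_{j=1}^g\phi_\pm(t_j)$ on the hyperplane $\sum_jt_j=0$. Expand this product into terms $\prod_j\hat k(t_j-2gb_j)$, with $b_j\in\{-1,0,1\}$. A term can be nonzero only if $2g|\sum_jb_j|\le g$, that is, only if $\sum_jb_j=0$. An even number of the $b_j$ are then nonzero, so the sign $\pm$ cancels. Hence $M\epsilon$ has the same law under both densities.

Now let $a$ be the normalized indicator of one group. The two laws $G_a$ do not depend on $n$. They are different, because their characteristic functions at $2g^{3/2}$ equal $(\pm1/2)^g$ and $g$ is odd. Lemma~\ref{le:two} completes the proof.
\end{proof}

Theorem~\ref{th:second} follows from a comparison lemma, proved by Lindeberg's replacement method. The useful observation is that moving $\epsilon$ in the direction $a$ changes the numerator of $T$ and leaves the denominator fixed.

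\begin{lemma}\label{le:lind}
Assume (d). Let $F$ and $F'$ satisfy (c) and have mean $0$, variance $1$, all moments finite, and third moments $\gamma$ and $\gamma'$. For every $\delta>0$,
\[
\sup_x|P_F(T\le x)-P_{F'}(T\le x)|\le Cn^\delta\big(|\gamma-\gamma'|n^{-1/2}+n^{-1}\big).
\]
The constant $C$ depends only on $\delta$, on the constants in (d), and on bounds for finitely many of the moments and of the integrals in (c).
\end{lemma}

\begin{proof}
Put $\eta=\delta/8$ and $h=n^{-\eta}$, and fix an even integer $k\ge1/\eta$. The first two steps apply to either law.

\emph{Truncation.} Let $\hat\sigma=\|M\epsilon\|/\sqrt{n-s}$. Choose a smooth $\chi:[0,\infty)\to[1/4,4]$ that is the identity on $[1/2,2]$ and is constant near $0$ and near $\infty$. Put $\bar\sigma=\chi(\hat\sigma)$. Lemma~\ref{le:var}, with $v_1(x)=x$ and $v_2(x)=x^2-1$, gives $E(\hat\sigma^2-1)^2\le C/n$. So $P(\bar\sigma\ne\hat\sigma)\le C/n$, and it suffices to compare the expectations of
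\[
I(\epsilon)=1\{a^T\epsilon\le x\bar\sigma(\epsilon)\}.
\]
If $|x|>n^\eta$, both expectations are within $P(|a^T\epsilon|\ge n^\eta/4)\le C/n$ of $1\{x>0\}$, because $E|a^T\epsilon|^k\le C$. So assume that $|x|\le n^\eta$.

\emph{Smoothing.} Let $K$ be a smooth, compactly supported function with $\int K=1$ and $\int v^jK(v)\,dv=0$ for $1\le j<k$. Put $\bar K(u)=\int_{-\infty}^{-u}K$. Since $Ma=0$ and $\|a\|=1$,
\[
\psi(\epsilon):=\int I(\epsilon+hva)K(v)\,dv=\bar K\Big(\frac{a^T\epsilon-x\bar\sigma(\epsilon)}h\Big).
\]
Let $q$ be the joint density of $\epsilon$. Taylor's formula gives
\[
|E\psi-EI|\le\Big\|\int\{q(\cdot-hva)-q\}K(v)\,dv\Big\|_{L^1}\le Ch^k\|\partial_a^kq\|_{L^1}.
\]
Now $\partial_a^kq/q=\langle a^{\otimes k},W\rangle$, where $W$ is the tensor of Lemma~\ref{le:var} with $v_j=f^{(j)}/f$. These $v_j$ have mean zero, because (c) makes every $f^{(j)}$ integrable. Hence $\|\partial_a^kq\|_{L^1}\le C$ and $|E\psi-EI|\le C/n$.

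\emph{Replacement.} The function $z\mapsto\chi(\|z\|)$ has directional derivatives of orders $1$ to $4$ that are bounded independently of the dimension. Also $\|M_i\|\le1$. Therefore $|\partial_i^j\bar\sigma|\le Cn^{-j/2}$ for $1\le j\le4$. By (d) and the chain rule,
\[
|\partial_i^j\psi|\le C\{(1+|x|)/h\}^jn^{-j/2}\le Cn^{\delta-j/2}\qquad(1\le j\le4).
\]
Change the law of the errors from $F$ to $F'$ one coordinate at a time, and expand $\psi$ to third order in that coordinate. The first two moments agree. So each step changes $E\psi$ by at most $Cn^\delta(|\gamma-\gamma'|n^{-3/2}+n^{-2})$. Sum over the $n$ steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:second}]
If $f=\nu*\varphi$ for a probability law $\nu$ and a normal density $\varphi$, the Cauchy--Schwarz inequality gives $\int(f^{(j)})^2/f\le\int(\varphi^{(j)})^2/\varphi$. So the bootstrap error laws and the laws $F_\theta$ satisfy (c) uniformly.

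(i) Since $T$ is scale invariant, we may compare the bootstrap law with the law of $\epsilon_1/\sigma$, whose third moment is $\gamma=\kappa_3/\sigma^3$. Theorem~\ref{th:cum}(i), together with $N_3\le N_2\to\infty$, gives $\hat\gamma-\gamma=O_p((1+N_3)^{-1/2})$. In particular, each moment of the bootstrap law is $O_p(1)$. Apply Lemma~\ref{le:lind} conditionally on the data, and note that $1+N_3\le n$. The last assertion follows from \eqref{key}.

(ii) Take $\theta=\frac12(1+N_3)^{-1/2}$ and put $u=\theta\pi_3(a)$, which tends to zero by (d). Under $F_\theta$, the characteristic function of $a^T\epsilon$ is $\Psi(t)e^{-\ii ut^3/6}$, where $\Psi(t)=\prod_j\phi_0(a_jt)$. By \eqref{chf},
\[
\exp\{-(b^2+\tfrac12)t^2-t^6\}\le\Psi(t)\le e^{-t^2/2}.
\]
The events $T\le0$ and $a^T\epsilon\le0$ coincide almost surely. The inversion formula gives
\[
P_{F_\theta}(T\le0)-P_{F_0}(T\le0)=\frac1\pi\int_0^\infty\Psi(t)\frac{\sin(ut^3/6)}t\,dt
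=\frac u{6\pi}\int_0^\infty t^2\Psi(t)\,dt+O(|u|^3).
\]
For large $n$ this is at least a constant times $|u|$ in absolute value. Apply Lemmas~\ref{le:tv} and \ref{le:two}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:cover}]
Pass to a subsequence along which $G_a(F)\to G$ and $\|a\|_\infty\to c$. If $c=0$, then $G$ is normal. If $c>0$, condition on all errors except the one with the largest weight. For large $n$, an interval of length $h$ then has $G_a(F)$-probability at most $\sup_yF([y,y+2h/c])$, which tends to zero with $h$. In both cases $G$ is continuous.

By Corollary~\ref{co:lasso}, the distribution function of $G_a(\hat F)$ converges to $G$ uniformly, in probability. For small $\eta>0$, choose $x_\pm$ with $G(x_\pm)=\alpha\pm\eta$. Then $P(x_-\le\hat q_\alpha\le x_+)\to1$, so $P(a^T\epsilon\le\hat q_\alpha)$ is within $\eta+o(1)$ of $\alpha$.
\end{proof}

\begin{thebibliography}{99}

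\bibitem{Ans} Anscombe, F. J. (1961). Examination of residuals. \emph{Proc. Fourth Berkeley Symp. Math. Statist. Probab.} \textbf{1}.

\bibitem{AT} Avram, F. and Taqqu, M. S. (1987). Noncentral limit theorems and Appell polynomials. \emph{Ann. Probab.} \textbf{15}.

\bibitem{BF81} Bickel, P. J. and Freedman, D. A. (1981). Some asymptotic theory for the bootstrap. \emph{Ann. Statist.} \textbf{9}.

\bibitem{BF83} Bickel, P. J. and Freedman, D. A. (1983). Bootstrapping regression models with many parameters. In \emph{A Festschrift for Erich L. Lehmann}. Wadsworth.

\bibitem{CG} Cai, T. T. and Guo, Z. (2017). Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity. \emph{Ann. Statist.} \textbf{45}. arXiv:1506.05539.

\bibitem{CJN} Cattaneo, M. D., Jansson, M. and Newey, W. K. (2018). Inference in linear regression models with many covariates and heteroscedasticity. \emph{J. Amer. Statist. Assoc.} \textbf{113}.

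\bibitem{CL} Chatterjee, A. and Lahiri, S. N. (2013). Rates of convergence of the adaptive LASSO estimators to the oracle distribution and higher order refinements by the bootstrap. \emph{Ann. Statist.} \textbf{41}.

\bibitem{EP} El Karoui, N. and Purdom, E. (2018). Can we trust the bootstrap in high-dimensions? The case of linear models. \emph{J. Mach. Learn. Res.} \textbf{19}.

\bibitem{Huber} Huber, P. J. (1973). Robust regression: asymptotics, conjectures and Monte Carlo. \emph{Ann. Statist.} \textbf{1}.

\bibitem{JK} Jaming, P. and Kolountzakis, M. N. (2003). Reconstruction of functions from their triple correlations. \emph{New York J. Math.} \textbf{9}.

\bibitem{KLR} Kagan, A. M., Linnik, Yu. V. and Rao, C. R. (1973). \emph{Characterization Problems in Mathematical Statistics}. Wiley.

\bibitem{KV} Kong, W. and Valiant, G. (2017). Spectrum estimation from samples. \emph{Ann. Statist.} \textbf{45}.

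\bibitem{Kot} Kotlarski, I. (1967). On characterizing the gamma and the normal distribution. \emph{Pacific J. Math.} \textbf{20}.

\bibitem{LP} Leeb, H. and P\"otscher, B. M. (2005). Model selection and inference: facts and fiction. \emph{Econometric Theory} \textbf{21}.

\bibitem{LB} Lei, L. and Bickel, P. J. (2021). An assumption-free exact test for fixed-design linear models with exchangeable errors. \emph{Biometrika} \textbf{108}.

\bibitem{LBE} Lei, L., Bickel, P. J. and El Karoui, N. (2018). Asymptotics for high dimensional regression M-estimates: fixed design results. \emph{Probab. Theory Related Fields} \textbf{172}.

\bibitem{LY} Liu, H. and Yu, B. (2013). Asymptotic properties of Lasso+mLS and Lasso+Ridge in sparse high-dimensional linear regression. \emph{Electron. J. Stat.} \textbf{7}. arXiv:1306.5505.

\bibitem{RLiu} Liu, R. Y. (1988). Bootstrap procedures under some non-i.i.d. models. \emph{Ann. Statist.} \textbf{16}.

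\bibitem{Lopes} Lopes, M. E. (2014). A residual bootstrap for high-dimensional regression with near low-rank designs. \emph{Adv. Neural Inf. Process. Syst.} \textbf{27}.

\bibitem{Mam89} Mammen, E. (1989). Asymptotics with increasing dimension for robust regression with applications to the bootstrap. \emph{Ann. Statist.} \textbf{17}.

\bibitem{Mam93} Mammen, E. (1993). Bootstrap and wild bootstrap for high dimensional linear models. \emph{Ann. Statist.} \textbf{21}.

\bibitem{MP} McCullagh, P. and Pregibon, D. (1987). $k$-statistics and dispersion effects in regression. \emph{Ann. Statist.} \textbf{15}.

\bibitem{Nav} Navidi, W. (1989). Edgeworth expansions for bootstrapping regression models. \emph{Ann. Statist.} \textbf{17}.

\bibitem{Puk} Pukelsheim, F. (1980). Multilinear estimation of skewness and kurtosis in linear models. \emph{Metrika} \textbf{27}.

\bibitem{SR} Sz\'ekely, G. J. and Rao, C. R. (2000). Identifiability of distributions of independent random variables by linear combinations and moments. \emph{Sankhy\=a A} \textbf{62}.

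\bibitem{WWW} Wen, K., Wang, T. and Wang, Y. (2025). Residual permutation test for regression coefficient testing. \emph{Ann. Statist.} \textbf{53}.

\bibitem{WY} Wu, Y. and Yang, P. (2020). Optimal estimation of Gaussian mixtures via denoised method of moments. \emph{Ann. Statist.} \textbf{48}.

\bibitem{ZY} Zhao, P. and Yu, B. (2006). On model selection consistency of Lasso. \emph{J. Mach. Learn. Res.} \textbf{7}.

\end{thebibliography}

\end{document}
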